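\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{claim}[equation]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{question}[equation]{Question}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ov}{\overline}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\DeclareMathOperator{\Sub}{Sub}
\DeclareMathOperator{\FSub}{FSub}
\DeclareMathOperator{\Cofr}{Cofr}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\Hom}{Hom}
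\DeclareMathOperator{\id}{id}

\title{Partial homotopies and spaces of holomorphic submersions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the space of holomorphic submersions from an $n$-dimensional Stein manifold to $\C^q$, $q<n$, is weakly homotopy equivalent to the space of $q$-tuples of pointwise independent $(1,0)$-forms. This is the full parametric h-principle for holomorphic submersions. We also prove it for targets such as projective spaces, Grassmannians and tori. The main step is a Runge theorem for families with any number of parameters, which we obtain by a construction loosely related to the partial homotopies of Bamler and Kleiner.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper treats a problem in complex analysis that has an analogue in Ricci flow. Bamler and Kleiner \cite{BK} introduced partial homotopies in order to turn a family of singular Ricci flows, whose singular sets jump with the parameter, into a continuous deformation of smooth metrics. In a similar spirit, we turn a family of holomorphic maps, whose critical sets jump with the parameter, into a continuous family of submersions.

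Let $X$ be a connected Stein manifold of dimension $n$. For a complex manifold $Y$, let $\Sub(X,Y)$ be the space of holomorphic submersions $X\to Y$. Let $\Cofr_q(X)$ be the space of \emph{$q$-coframes}, that is, $q$-tuples of continuous, pointwise linearly independent $(1,0)$-forms on $X$. All spaces carry the compact-open topology.

Our first result determines the weak homotopy type of $\Sub(X,\C^q)$.

\begin{theorem}\label{thm_euclid}
If $1\le q<n$, then the map $\Sub(X,\C^q)\to\Cofr_q(X)$, $f\mapsto df$, is a weak homotopy equivalence.
\end{theorem}

The second result allows other targets. A \emph{formal submersion} is a continuous bundle map $TX\to TY$ that is complex linear and surjective on each fiber. These form a space $\FSub(X,Y)$. We call $Y$ \emph{admissible} if it is one of the following:
\begin{enumerate}[label=(\roman*)]
\item a smooth algebraic variety with finitely many algebraic actions of $(\C,+)$ whose generating vector fields span every tangent space;
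\item a quotient $\C^q/\Gamma$ by a discrete subgroup.
\end{enumerate}
The varieties in (i) are the flexible ones, in the terminology of \cite{AFKKZ}. They include $\C^q$ and all algebraic homogeneous spaces of connected semisimple groups, in particular projective spaces and Grassmannians.

\begin{theorem}\label{thm_general}
If $Y$ is admissible and $1\le\dim Y<n$, then $\Sub(X,Y)\hookrightarrow\FSub(X,Y)$ is a weak homotopy equivalence.
\end{theorem}

Obstruction theory now gives the following.

\begin{corollary}\label{cor_conn}
If $1\le q<n$, then $\Sub(X,\C^q)$ is $(n-2q)$-connected. For $q=1$ we have $\pi_{n-1}\Sub(X,\C)\cong H^n(X;\mathbb Z)$. In particular, any two holomorphic functions without critical points on a Stein surface are joined by a path of such functions.
\end{corollary}

We pause to review the history of the problem.

Theorem~\ref{thm_general} is the holomorphic counterpart of Phillips' theorem on smooth submersions of open manifolds \cite{Ph}. The holomorphic story begins with Gunning and Narasimhan \cite{GN}, who found a function without critical points on every open Riemann surface. See \cite{ALa} for the parametric version. Eliashberg and Gromov \cite{EG} proved the h-principle for holomorphic immersions $X\to\C^q$ with $q>n$, and its parametric form can be found in \cite{Ko}.

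The range $q<n$ was opened up by Forstneri\v c \cite{F03}. He showed that every $q$-coframe is homotopic to the differential of a holomorphic submersion, so the map in Theorem~\ref{thm_euclid} is surjective on $\pi_0$. He obtained the corresponding statement for paths under the stronger assumption $q\le n-2$, and he treated other targets, including projective spaces and Grassmannians, in \cite{F04}. An account is given in \cite[Chapter 9]{F17}. This left open the case of paths for $q=n-1$ and the parametric h-principle in general. As far as we know, both have remained open since then.

\medskip
Two further results lie behind these theorems. Let $P$ be a finite simplicial complex of any dimension.

\begin{theorem}\label{thm_runge}
Let $Y$ be admissible with $1\le\dim Y<n$, and let $K\subset\C^n$ be compact and convex. Every continuous family $(f_p)_{p\in P}$ of holomorphic submersions from a neighborhood of $K$ to $Y$ can be approximated, uniformly on $P\times K$, by a continuous family of holomorphic submersions $\C^n\to Y$.
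\end{theorem}

The heart of the paper is a statement about avoiding a moving subvariety. The only assumption on how the subvariety moves is that its graph is closed.

\begin{theorem}\label{thm_avoid}
Let $K\subset L\subset\C^n$, $n\ge2$, be nonempty compact convex sets. Let $Z\subset P\times\C^n$ be closed, and suppose that each fiber $Z_p$ is an algebraic set of dimension at most $n-2$ that is disjoint from $K$. Let $N\subset P$ be a closed set such that $Z_p\cap L=\emptyset$ for $p\in N$. Then for every $\eps>0$ there is a continuous family of entire maps $\varphi_p:\C^n\to\C^n$ such that:
\begin{enumerate}[label=(\alph*)]
\item $\det D\varphi_p\neq0$ on $L$, and $\varphi_p(L)\cap Z_p=\emptyset$.
\item $|\varphi_p-\id|<\eps$ on $K$.
\item $\varphi_p=\id$ for $p\in N$.
\end{enumerate}
\end{theorem}

Codimension two is essential to our argument, so it says nothing about the following well-known problem; see \cite{G86,F03}.

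\begin{question}
Does Theorem~\ref{thm_euclid}, or at least its surjectivity on $\pi_0$, hold for $q=n\ge2$?
\end{question}

\subsection*{Discussion of the proof}
We first recall how Forstneri\v c approximates a single submersion $f$ on a convex set $K$ by a submersion on a larger convex set $L$. A generic polynomial approximation $F$ has a critical set $Z$ of dimension at most $q-1\le n-2$. One finds an automorphism $\varphi$ of $\C^n$ that is close to the identity on $K$ and moves $L$ off $Z$. Then $F\circ\varphi$ is the desired submersion.

In a family, the critical sets $Z_p$ become singular, change topology and have components that escape to infinity. The automorphisms constructed for different $p$ have no reason to fit together. One can try to avoid all the $Z_p$ at once. But with $k$ parameters they sweep out a variety whose dimension can be $q-1+k$, and this has codimension two only if $q\le n-1-k$. For $k=1$ we recover the restriction mentioned above.

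Bamler and Kleiner faced the same difficulty with the singular sets of Ricci flows, and we take two general cues from their solution. First, we keep a continuous family of singular objects and make no attempt to stratify the parameter space by the type of singularity. Second, we make separate choices over the simplices of a fine triangulation, at scales that grow geometrically with the dimension of the simplex. We then reconcile these choices by a move that resembles their removal of a disk: we make the given object standard on a small ball, and then inflate that ball by a map that respects the singular structure.

In our setting the move takes a map $\varphi$ with $\varphi(L)\cap Z_p=\emptyset$ to the maps $z\mapsto\Theta_t(\varphi(tz))$. Here $\Theta_t$ is an automorphism of $\C^n$ that fixes $Z_p$ and imitates the dilation $z\mapsto z/t$. For small $t$ only the part of $\varphi$ near the identity is still visible, and it can be removed by linear interpolation. The important point is that $\Theta_t$ does not depend on $\varphi$. It is needed for only one subvariety at a time, and it costs only a fixed factor in accuracy.

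No theorem of \cite{BK} is used. The automorphisms $\Theta_t$ come from Anders\'en--Lempert theory \cite{AL,FR} and a bracket identity of Kaliman and Kutzschebauch \cite{KK}. The way we assemble the local choices is close to Uspenskij's selection theorem \cite{U} and to Weiss' lemma on microfibrations \cite{W}. The passage from convex sets to Stein manifolds follows the scheme of \cite{F03,F04}.

\subsection*{Organization of the paper}
Sections~\ref{sec_conv} and~\ref{sec_prelim} fix notation and state the results that we quote. In Section~\ref{sec_singular} we approximate a family of holomorphic maps by one whose critical sets are algebraic of codimension two. Section~\ref{sec_prep} constructs the inflating automorphisms. Partial homotopies are introduced in Section~\ref{sec_partial}, where we prove Theorem~\ref{thm_avoid}. In Section~\ref{sec_deform} we deform families of formal submersions into holomorphic ones. The remaining results of the introduction are deduced in Section~\ref{sec_proofs}.

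\section{Conventions}\label{sec_conv}

Throughout, $Y$ is an admissible manifold of dimension $q$ with $1\le q<n$, $P$ is a finite simplicial complex and $Q\subset P$ is a subcomplex. A \emph{family} always depends continuously on its parameters. A family has a property \emph{near} a compact set if it has that property on a neighborhood that is independent of the parameters.

We identify $TX$ with the holomorphic tangent bundle. Let $\cF\to X$ be the fiber bundle of triples $(x,y,\vartheta)$, where $\vartheta:T_xX\to T_yY$ is complex linear and surjective. Formal submersions are the continuous sections of $\cF$. We write $df$ for the section defined by a holomorphic submersion $f$. Closeness is measured in fixed complete Riemannian metrics on $Y$ and $\cF$. Two families of sections that are close enough over a compact set are joined there by the \emph{short homotopy}, which runs along geodesics of the fibers.

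\section{Preliminaries}\label{sec_prelim}

\subsection{Sprays}
Let $V_1,\dots,V_\nu$ be the vector fields in the definition of admissibility; for $Y=\C^q/\Gamma$ take the coordinate fields. For $t\in\C^\nu$, let $s_t$ be the automorphism of $Y$ obtained by flowing along $V_1$ for time $t_1$, then along $V_2$ for time $t_2$, and so on. Then $s_0=\id$, and $t\mapsto s_t(y)$ is a submersion at $t=0$. For $t=(t^1,\dots,t^m)\in\C^{m\nu}$ put
\[ S(t;y):=s_{t^m}\circ\dots\circ s_{t^1}(y). \]
Since $s$ is a dominating spray, the parametric Oka principle holds for $Y$; see \cite{G89} and \cite[Theorem 5.4.4]{F17}.

\begin{theorem}\label{thm_oka}
Let $A$ be a compact holomorphically convex subset of a Stein manifold $X$. Let $g_p:X\to Y$ be a family of continuous maps that are holomorphic near $A$, and holomorphic on $X$ for $p$ near $Q$. Then $(g_p)$ is homotopic to a family of holomorphic maps. The homotopy can be chosen holomorphic near $A$, arbitrarily close to $g_p$ on $A$, and stationary for $p$ near $Q$.
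\end{theorem}

In the next two lemmas $A\subset B$ are compact subsets of a complex manifold, and $A$ has a basis of Stein neighborhoods.

\begin{lemma}\label{lem_complement}
A family of complex subbundles of a trivial bundle near $B$ that is holomorphic near $A$ has a family of complements that is holomorphic near $A$.
\end{lemma}

\begin{proof}
For a fixed parameter, Cartan's Theorem B gives a holomorphic complement near $A$. It remains a complement for nearby parameters. Complements correspond to projections onto the given subbundle, and these form an affine space. So we may patch the local choices with a partition of unity in the parameter. We then patch the result with the orthogonal projection, using a cutoff function that equals $1$ near $A$.
\end{proof}

\begin{lemma}\label{lem_lift}
Let $g_{p,u}$, $(p,u)\in P\times[0,1]$, be a family of continuous maps from a neighborhood of $B$ to $Y$ that are holomorphic near $A$. Then for some $m\ge2$ there is a family of continuous maps $\xi_p$ from a neighborhood of $B$ to $\C^{m\nu}$, holomorphic near $A$, such that:
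\begin{enumerate}[label=(\alph*)]
\item $g_{p,1}(x)=S(\xi_p(x);g_{p,0}(x))$.
\item The map $t\mapsto S(t;g_{p,0}(x))$ is a submersion at $t=\xi_p(x)$.
\item $\xi_p=0$ whenever $g_{p,u}$ is independent of $u$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma~\ref{lem_complement}, choose complements $W_{p,u}(x)\subset\C^\nu$ to the kernel of the differential of $t\mapsto s_t(g_{p,u}(x))$ at $0$. This map sends a small ball in $W_{p,u}(x)$ biholomorphically onto a neighborhood of $g_{p,u}(x)$, whose size is uniform by compactness. So for large $m$ and $i=1,\dots,m$ there is a unique small $\xi^i_p(x)\in W_{p,(i-1)/m}(x)$ with
\[ g_{p,i/m}(x)=s_{\xi^i_p(x)}\big(g_{p,(i-1)/m}(x)\big). \]
It is continuous in $(p,x)$ and holomorphic in $x$ near $A$. Set $\xi_p=(\xi^1_p,\dots,\xi^m_p)$. Assertion (b) holds because $\xi^m_p$ is small, and (c) follows from uniqueness.
\end{proof}

\subsection{Convex bumps}
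Let $A\subset X$ be a compact strongly pseudoconvex domain. A compact set $B$ is a \emph{convex bump} on $A$ if the following holds: $A\cup B$ is again such a domain, the closures of $A\setminus B$ and $B\setminus A$ are disjoint, and $B$ and $A\cap B$ are convex in holomorphic coordinates defined near $B$.

\begin{theorem}[{\cite{HL}, \cite[\S5.10]{F17}}]\label{thm_bumps}
Let $\tau$ be a smooth strictly plurisubharmonic function on an open subset of $X$. Suppose that $\{\tau\le b\}$ is compact and that $[a,b]$ contains no critical value of $\tau$. Then $\{\tau\le b\}$ is obtained from $\{\tau\le a\}$ by attaching finitely many convex bumps in succession.
\end{theorem}

\begin{theorem}[{\cite[Theorem 4.1]{F03}}]\label{thm_split}
Let $B$ be a convex bump on $A$, and let $W$ be a neighborhood of $A\cap B$. There are neighborhoods $A'\supset A$, $B'\supset B$ and $C'\supset A\cap B$ with the following property. Given $\eps>0$, every injective holomorphic map $\gamma:W\to X$ that is close enough to the identity satisfies
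\[ \gamma\circ\alpha=\beta\quad\text{on }C'. \]
Here $\alpha:A'\to X$ and $\beta:B'\to X$ are injective holomorphic maps that are $\eps$-close to the identity and depend continuously on $\gamma$.
\end{theorem}

For $\gamma=\id$ the maps $\alpha$ and $\beta$ patch together to an embedding near $A\cup B$. After composing with its inverse and shrinking the neighborhoods, we may assume that $\alpha=\beta=\id$ in this case.

\subsection{Handles}
The next theorem collects the standard description of critical levels and Mergelyan's theorem for totally real handles. See \cite[\S6]{F03} and \cite[\S\S3.8, 3.10, 3.11, 5.11]{F17}.

\begin{theorem}\label{thm_handle}
Let $K\subset X$ be compact and holomorphically convex, and let $U\supset K$ be open. There is a smooth strictly plurisubharmonic Morse exhaustion $\rho$ of $X$, having $0$ as a regular value, such that $K\subset\{\rho\le0\}\subset U$ and the following holds. For each critical value $c$ there are numbers $a_0<a<c<b$, arbitrarily close to $c$, a disk $E$ and a function $\tau$ such that, with $A:=\{\rho\le a\}$:
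\begin{enumerate}[label=(\alph*)]
\item In a holomorphic chart, $E$ is a closed ball in $\R^k\times\{0\}\subset\C^n$ for some $0\le k\le n$. Moreover $E\cap A=\partial E$.
\item The set $\{\tau\le1\}$ is compact, $\tau$ is smooth and strictly plurisubharmonic near it, and $\tau$ has no critical values in $(0,1]$. Moreover
\[ \{\rho\le a_0\}\subset\{\tau\le0\}\subset A\cup E,\qquad \{\rho\le b\}\subset\{\tau\le1\}. \]
\item Let $\xi$ be a holomorphic map from a neighborhood of $A$ to $\C^M$. Let $\xi_E:E\to\C^M$ and $\omega:TX|_E\to\C^M$ be smooth, with $\omega$ complex linear on fibers and $\omega|_{TE}=d\xi_E$. Suppose that $(\xi_E,\omega)=(\xi,d\xi)$ near $\partial E$. Then there are holomorphic maps near $A\cup E$ whose $1$-jets approximate $(\xi,d\xi)$ uniformly on $A$ and $(\xi_E,\omega)$ uniformly on $E$.
\end{enumerate}
\end{theorem}

\subsection{Convex integration}
Let $E\subset\R^k$ be a closed ball. A \emph{principal subspace} of the jet space $J^1(E,\R^l)$ is obtained by fixing the base point, the value, and the derivative along a hyperplane. An open subset of $J^1(E,\R^l)$ is \emph{ample} if each component of its intersection with a principal subspace has that whole subspace as its convex hull.

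\begin{theorem}[{\cite[\S2.4]{G86}, \cite[Chapter 18]{EM}}]\label{thm_ci}
Let $R\subset P\times J^1(E,\R^l)$ be open, with ample fibers $R_p$. Consider a family of sections of $R_p\to E$ that are $1$-jets of smooth maps near $\partial E$, and on all of $E$ for $p$ near $Q$. This family is homotopic, through families of sections of $R_p$, to a family of $1$-jets of smooth maps. The homotopy is stationary near $\partial E$ and for $p$ near $Q$.
\end{theorem}

\section{Families of singular maps}\label{sec_singular}

The \emph{critical set} of a holomorphic map to $Y$ is the set of points at which its differential is not surjective. We show that critical sets can be made algebraic and of codimension two for all parameters at once.

\begin{proposition}\label{prop_generic}
Let $L\subset\C^n$ be compact and convex, and let $h_p$ be a family of holomorphic maps from a neighborhood of $L$ to $Y$. Then
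\[ h_p=S(\xi_p;y_p) \]
for a family of points $y_p\in Y$ and a family of holomorphic maps $\xi_p$ from a neighborhood of $L$ to some $\C^M$. Moreover, $\xi_p$ can be approximated uniformly on $P\times L$ by a family of polynomial maps $\xi'_p$ with the following property. For every $p$, the critical set of $S(\xi'_p;y_p):\C^n\to Y$ is algebraic of dimension at most $n-2$.
\end{proposition}

\begin{proof}
Assume that $0\in L$ and apply Lemma~\ref{lem_lift} to the homotopy $h_p(uz)$. This gives the first statement, with $y_p=h_p(0)$, $M=m\nu$ and $m\ge2$.

For $y\in Y$, let $J_y$ be the set of pairs $(t,\omega)\in\C^M\times\Hom(\C^n,\C^M)$ for which $\partial_tS(t;y)\circ\omega$ is not surjective. This set is algebraic. A point $z$ is critical for $S(\xi;y)$ exactly when $(\xi(z),d\xi(z))\in J_y$.

\begin{claim}
$J_y$ has codimension at least $2$.
\end{claim}

\begin{proof}
Let $\Sigma_y\subset\C^\nu$ be the critical set of $t\mapsto s_t(y)$. It is a proper algebraic subset, because $0\notin\Sigma_y$. Every $s_t$ is an automorphism. So $\partial_tS(t;y)$ is surjective unless $t^1\in\Sigma_y$ and $t^2\in\Sigma_{s_{t^1}(y)}$. These two conditions define a set of codimension at least $2$. For all other $t$, the condition on $\omega$ has codimension $n-q+1\ge2$.
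\end{proof}

Let $\cP_d$ be the space of polynomial maps $\C^n\to\C^M$ of degree at most $d$. Let $B_d\subset\cP_d$ consist of those $\xi$ for which, for some $y$, the critical set of $S(\xi;y)$ has dimension at least $n-1$.

\begin{claim}
If $d\ge2l-1$, then $B_d$ lies in an algebraic subset of $\cP_d$ of codimension at least $l-q$.
\end{claim}

\begin{proof}
Suppose first that $Y$ is of type (i). Let $I$ be the constructible set of tuples $(\xi,y,z_1,\dots,z_l)$ in which the $z_i$ are distinct critical points of $S(\xi;y)$. The $1$-jets of elements of $\cP_d$ at $l$ distinct points can be prescribed freely. So the previous claim gives
\[ \dim I\le\dim\cP_d+q+ln-2l. \]
The fiber of $I$ over a point of $B_d$ has dimension at least $l(n-1)$. The claim follows by subtracting. If $Y=\C^q/\Gamma$, then $J_y$ does not depend on $y$, and we make the same count without $y$.
\end{proof}

Choose $l$ with $2(l-q)>\dim P$. By polynomial approximation on $L$ and a partition of unity on $P$, we can approximate $\xi_p$ by a piecewise linear map $p\mapsto\xi''_p\in\cP_d$ for some $d\ge2l-1$. The set $\{\xi-\xi''_p:\xi\in B_d,\ p\in P\}$ has measure zero in $\cP_d$. Take a small $\zeta$ outside it and put $\xi'_p:=\xi''_p+\zeta$.
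\end{proof}

\section{Preparatory results}\label{sec_prep}

In this section $Z\subset\C^n$, $n\ge2$, is a single algebraic set of dimension at most $n-2$.

\subsection{Vector fields vanishing on a subvariety}
Call a polynomial vector field \emph{special} if it is a finite sum of Lie brackets $[\mathsf a,\mathsf b]$, where $\mathsf a$ and $\mathsf b$ are complete polynomial vector fields that vanish on $Z$. The next lemma is due to Kaliman and Kutzschebauch \cite{KK}; we include its short proof.

\begin{lemma}\label{lem_special}
Let $K$ be a compact convex set disjoint from $Z$. Every holomorphic vector field near $K$ is a uniform limit on $K$ of special vector fields.
\end{lemma}

\begin{proof}
Let $V,W$ be linearly independent constant vector fields. Let $x$ be a linear function with $Vx=1$ and $Wx=0$. Let $f,g$ be polynomials that vanish on $Z$ and satisfy $Vf=0$ and $Wg=0$. The fields $fV$, $xfV$, $gW$ and $xgW$ are complete and vanish on $Z$, and
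\[ [fV,xgW]-[xfV,gW]=fg\,W. \]
We may multiply $f$ by any polynomial in $\ker V$ and $g$ by any polynomial in $\ker W$. Products of such polynomials span the polynomial ring. Hence $a\,fg\,W$ is special for every polynomial $a$.

Fix $z\notin Z$. The projective closure of $Z$ has dimension at most $n-2$. So for a generic direction $W$ it is disjoint from the projective line through $z$ with direction $W$. The projection along $W$ then maps $Z$ onto an algebraic set that does not contain the image of $z$. Thus there is a polynomial $g$ with $Wg=0$, $g|_Z=0$ and $g(z)\ne0$. Taking $n$ independent generic directions, we find that the fields $fg\,W$ span $T_z\C^n$.

By compactness, finitely many of these fields span the tangent space at every point of $K$. By Theorem B, every holomorphic vector field near $K$ is a combination of them with holomorphic coefficients. Now approximate the coefficients by polynomials.
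\end{proof}

\subsection{Inflating a ball}

\begin{proposition}\label{prop_inflate}
Let $K'$ be a compact convex set that contains $0$ and is disjoint from $Z$. Let $0<r<1$ and $\delta>0$. Then there is a family $(\Theta_t)_{t\in[r,1]}$ of holomorphic automorphisms of $\C^n$ that fix $Z$ pointwise, such that $\Theta_1=\id$ and
\[ |\Theta_t(w)-w/t|<\delta\qquad\text{for all } w\in tK'. \]
\end{proposition}

\begin{proof}
The Euler field $\sum z_i\partial_{z_i}$ carries $w\in tK'$ to $w/t$ in time $u=\log(1/t)$, and the trajectory stays in $K'$. By Lemma~\ref{lem_special}, approximate the Euler field by a special field $\mathsf v$ on a slightly larger convex set. By Gronwall's inequality we can arrange that the time-$u$ flow of $\mathsf v$ is defined on $tK'$ and is $\delta/2$-close to $w/t$ there, for all $t\in[r,1]$.

For each bracket $[\mathsf a,\mathsf b]$ in $\mathsf v$, form the commutator of the time-$\sqrt u$ flows of $\mathsf a$ and $\mathsf b$. Let $\Psi_u$ be the composition of these commutators. It is an automorphism that fixes $Z$ pointwise and depends continuously on $u\ge0$. Locally uniformly,
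\[ \Psi_u=\id+u\,\mathsf v+O(u^{3/2}). \]
As for Euler's method, the iterates $(\Psi_{u/m})^m$ converge to the flow of $\mathsf v$, uniformly on compact subsets of its domain in $(u,w)$; see \cite[\S4.8]{F17}. Take $\Theta_t:=(\Psi_{\log(1/t)/m})^m$ for one large $m$.
\end{proof}

\section{Partial homotopies}\label{sec_partial}

\subsection{General setup}
Let $K,L,Z,N$ and $\eps$ be as in Theorem~\ref{thm_avoid}, and put $k:=\dim P$. Since $Z$ is closed, we may enlarge $K$ and $L$ slightly and translate so that $0\in\Int K$. For the same reason we can fix:
\begin{itemize}
\item a compact convex set $K'$ with $K\subset\Int K'$ and $K'\cap Z_p=\emptyset$ for all $p$;
\item an open set $N'\supset N$ such that $Z_p\cap L=\emptyset$ for all $p\in\ov{N'}$.
\end{itemize}
Let $\cO$ be the space of entire maps $\C^n\to\C^n$. Choose $r\in(0,1)$ with $rL\subset\Int K$. Then choose $\bar\eps\in(0,\eps]$ so small that:
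\begin{enumerate}[label=(\Roman*)]
\item the $\bar\eps/r$-neighborhood of $K$ lies in $K'$;
\item every $\varphi\in\cO$ with $|\varphi-\id|<\bar\eps$ on $K$ satisfies $\det D\varphi\ne0$ on $rL$.
\end{enumerate}
Condition (II) can be met by Cauchy's estimates. Our scales are
\[ \Lambda:=2/r,\qquad \eps_j:=\Lambda^{j-k-1}\bar\eps\quad(j=0,\dots,k+1). \]
For $p\in P$ and $\delta>0$ set
\[ \cR_p(\delta):=\Big\{\varphi\in\cO:\ \det D\varphi\ne0\text{ on }L,\ \ \varphi(L)\cap Z_p=\emptyset,\ \ \max_K|\varphi-\id|<\delta\Big\}. \]
Because $Z$ is closed, the set of pairs $(p,\varphi)$ with $\varphi\in\cR_p(\delta)$ is open in $P\times\cO$. Our goal is a family with $\varphi_p\in\cR_p(\bar\eps)$ for all $p$ and $\varphi_p=\id$ for $p\in N$.

\subsection{Definition of a partial homotopy}
A \emph{contraction} is a continuous map $H:\cO\times[0,1]\to\cO$ such that $H(\varphi,0)=\varphi$ and such that $H(\varphi,1)$ does not depend on $\varphi$. We call $H(\varphi,1)$ its \emph{endpoint}.

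\begin{definition}\label{def_partial}
Let $-1\le j\le k$. A \textbf{partial homotopy of height $j$} consists of:
\begin{itemize}
\item the collection $\cU_{-1}=\{N'\}$ and finite open covers $\cU_0,\dots,\cU_j$ of $P$;
\item a compact set $\cC_U\subset\cO$ for each $U\in\cU_i$, with $\cC_{N'}=\{\id\}$ for $i=-1$;
\item a contraction $H_U$ with endpoint in $\cC_U$ for each $U\in\cU_i$ with $i\ge0$.
\end{itemize}
We regard members of different collections $\cU_i$ as distinct, and we require:
\begin{enumerate}[label=(\arabic*)]
\item If $U\in\cU_i$, then $\cC_U\subset\cR_p(\eps_{i+1})$ for all $p\in\ov U$.
\item If $U\in\cU_i$ meets $U'\in\cU_{i'}$ and $i'<i$, then $H_U(\cC_{U'}\times[0,1])\subset\cC_U$.
\end{enumerate}
\end{definition}

Thus $H_U$ is required to avoid the singular set only over $U$, and only when it is applied to maps that arose at lower heights. The cover $\cU_i$ will be used for the simplices of dimension $i$. By the choice of $N'$, a partial homotopy of height $-1$ exists.

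\subsection{Constructing a family from a partial homotopy}

\begin{proposition}\label{prop_assemble}
If there is a partial homotopy of height $k$, then there is a family $\varphi_p\in\cR_p(\bar\eps)$, $p\in P$, with $\varphi_p=\id$ for $p\in N$.
\end{proposition}

\begin{proof}
Subdivide $P$ so finely that, for every $i\ge0$, each closed vertex star of the barycentric subdivision lies in a member of $\cU_i$. A vertex $v$ of the barycentric subdivision has \emph{type} $i$ if it is the barycenter of an $i$-simplex. For such a vertex choose $U_v\in\cU_i$ containing its closed star. Adjacent vertices have different types.

Let $\lambda_{-1}:P\to[0,1]$ be continuous, equal to $1$ on $N$ and supported in $N'$. Let $\lambda_v$ be $1-\lambda_{-1}$ times the barycentric coordinate of $v$. Let $\lambda_i$ be the sum of the $\lambda_v$ over the vertices of type $i$. At each point at most one term of this sum is nonzero. Put $\mu_i:=\lambda_{-1}+\dots+\lambda_i$, so that $\mu_k\equiv1$.

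We define $\varphi^i_p$ on $\{\mu_i>0\}$ by induction, starting from $\varphi^{-1}_p:=\id$. If $\lambda_i(p)=0$, put $\varphi^i_p:=\varphi^{i-1}_p$. If $\lambda_v(p)>0$ for a vertex $v$ of type $i$, put
\[ \varphi^i_p:=H_{U_v}\Big(\varphi^{i-1}_p,\ \frac{\lambda_v(p)}{\mu_i(p)}\Big). \]
When $\mu_{i-1}(p)=0$ the second argument equals $1$, and the expression denotes the endpoint of $H_{U_v}$. By Property (2) and induction,
\begin{equation}\label{eq_inC}
\varphi^i_p\in\cC_U\quad\text{for some }U\in\cU_{-1}\cup\dots\cup\cU_i\text{ with }p\in U.
\end{equation}

We check that $\varphi^i$ is continuous. On $\{\mu_{i-1}>0\}$ this follows by induction, since $H_{U_v}(\varphi,0)=\varphi$. Suppose that $\mu_{i-1}(p_0)=0<\lambda_v(p_0)$. Then $\lambda_v/\mu_i\to1$ as $p\to p_0$. By \eqref{eq_inC}, the maps $\varphi^{i-1}_p$ stay in a fixed compact subset of $\cO$. So $\varphi^i_p$ converges to the endpoint of $H_{U_v}$, which is $\varphi^i_{p_0}$.

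Set $\varphi_p:=\varphi^k_p$. By \eqref{eq_inC} and Property (1), $\varphi_p\in\cR_p(\eps_{k+1})=\cR_p(\bar\eps)$. On $N$ all $\lambda_v$ vanish, so $\varphi_p=\id$ there.
\end{proof}

\subsection{The basic move}
The next lemma concerns a single parameter. It is important that $\Lambda$ depends only on $K$ and $L$, and not on $Z_p$.

\begin{lemma}\label{lem_move}
For every $p\in P$ and $0<\delta\le\bar\eps$ there is a contraction $H$, with endpoint in $\cR_p(\Lambda\delta)$, such that
\[ H\big(\cR_p(\delta)\times[0,1]\big)\subset\cR_p(\Lambda\delta). \]
\end{lemma}

\begin{proof}
Let $\Theta_t$ be given by Proposition~\ref{prop_inflate} for $Z_p$, $K'$, $r$ and $\delta$. Define $H(\varphi,\cdot)$ as the concatenation of the two paths
\begin{align}
z&\longmapsto\Theta_t\big(\varphi(tz)\big), && t\text{ decreasing from }1\text{ to }r,\label{eq_path1}\\
z&\longmapsto\Theta_r\big(\varphi_u(rz)\big), && \varphi_u:=(1-u)\varphi+u\id,\quad u\in[0,1].\label{eq_path2}
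\end{align}
This is a contraction with endpoint $z\mapsto\Theta_r(rz)$.

Let $\varphi\in\cR_p(\delta)$. Since $tL\subset L$, the map $z\mapsto\varphi(tz)$ is locally biholomorphic along $L$ and sends $L$ into $\C^n\setminus Z_p$. The same is true of $z\mapsto\varphi_u(rz)$. Indeed, $|\varphi_u-\id|<\delta$ on $K$, so (II) applies, and $\varphi_u(rL)\subset\varphi_u(K)\subset K'$ by (I). Each $\Theta_t$ is an automorphism of $\C^n\setminus Z_p$. So the maps \eqref{eq_path1} and \eqref{eq_path2} have these two properties as well.

It remains to estimate them on $K$. Let $z\in K$, $t\in[r,1]$, $u\in[0,1]$ and $w:=\varphi_u(tz)$. Since $tz\in K$, we have $|w/t-z|<\delta/r$. By (I), $w\in tK'$. Therefore
\[ |\Theta_t(w)-z|\le|\Theta_t(w)-w/t|+|w/t-z|<\delta+\delta/r\le\Lambda\delta. \]
The statements about the endpoint use only $\varphi_1=\id$, so they hold even if $\cR_p(\delta)$ is empty.
\end{proof}

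\subsection{Enlarging a partial homotopy}

\begin{proposition}\label{prop_enlarge}
For $0\le j\le k$, every partial homotopy of height $j-1$ extends to one of height $j$.
\end{proposition}

\begin{proof}
Fix $p_0\in P$. Let $\cC$ be the union of the sets $\cC_{U'}$ over all $U'\in\cU_{-1}\cup\dots\cup\cU_{j-1}$ with $p_0\in\ov{U'}$. By Property (1), $\cC$ is a compact subset of $\cR_{p_0}(\eps_j)$. Let $H$ be the contraction of Lemma~\ref{lem_move} for $p_0$ and $\delta=\eps_j$. Let $\cC'$ be the union of $H(\cC\times[0,1])$ and the endpoint of $H$. This is a compact subset of $\cR_{p_0}(\eps_{j+1})$.

By openness, $p_0$ has an open neighborhood $U$ such that $\cC'\subset\cR_p(\eps_{j+1})$ for all $p\in\ov U$. Shrink $U$ so that it misses each of the finitely many earlier sets $U'$ with $p_0\notin\ov{U'}$. Then $H_U:=H$ and $\cC_U:=\cC'$ satisfy Properties (1) and (2). Let $\cU_j$ be a finite cover of $P$ by such sets $U$.
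\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_avoid}]
Apply Proposition~\ref{prop_enlarge} for $j=0,\dots,k$, and then Proposition~\ref{prop_assemble}.
\end{proof}

\section{Deforming families of formal submersions}\label{sec_deform}

\subsection{Statement of the main result and setup}
We say that a family $\theta=(\theta_p)_{p\in P}$ in $\FSub(X,Y)$ is \emph{solved over} a compact set $A$ if $\theta_p$ is the differential of a holomorphic map near $A$ for all $p$, and on all of $X$ for $p$ near $Q$.

\begin{theorem}\label{thm_main}
Let $K\subset X$ be compact and holomorphically convex, possibly empty, and let $\theta$ be solved over $K$. Then $\theta$ is homotopic in $\FSub(X,Y)$ to a family in $\Sub(X,Y)$. The homotopy can be chosen stationary for $p\in Q$ and arbitrarily close to $\theta$ over $K$.
\end{theorem}

A pair of compact sets $A\subset A'$ is \emph{extendable} if every family $\theta$ that is solved over $A$ is homotopic to one that is solved over $A'$. We require that the homotopy be stationary for $p$ near $Q$, and that it can be taken arbitrarily close to $\theta$ over $A$. This relation is transitive.

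Suppose that $A'$ is a smoothly bounded domain, or such a domain with a disk attached. Then it suffices to find a family $f'_p$ of submersions near $A'$, equal to the given maps for $p$ near $Q$, and a suitable homotopy from $\theta$ to $df'$ \emph{over $A'$ only}. Indeed, $\cF$ is a fiber bundle and $A'$ is a neighborhood deformation retract. So such a homotopy extends to a neighborhood of $A'$ with the same two ends. It then extends to $X$ by cutting off its time parameter.

\subsection{Approximation on convex sets}

\begin{proposition}\label{prop_convex}
Let $K\subset L\subset\C^n$ be nonempty compact convex sets. Let $f_p$ be a family of holomorphic submersions to $Y$, defined near $K$ for all $p$ and near $L$ for $p$ near $Q$. Then there is a family $G_p$ of holomorphic submersions near $L$ that is arbitrarily close to $f_p$ on $K$ and equals $f_p$ for $p$ near $Q$.
\end{proposition}

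\begin{proof}
Choose compact convex sets $K'\subset L'$ and an open convex set $\Omega\supset L'$, with $K\subset\Int K'$ and $L\subset\Int L'$. Take them so small that $f_p$ is defined near $K'$ for all $p$, and on $\Omega$ for $p$ near $Q$. Precomposing with a radial retraction, cut off in $p$, we extend $f_p$ from a neighborhood of $K'$ to a family of continuous maps on $\Omega$, without changing it for $p$ near $Q$. Theorem~\ref{thm_oka} gives holomorphic maps $h_p:\Omega\to Y$ that are close to $f_p$ on $K'$ and equal to $f_p$ for $p$ in a closed neighborhood $N$ of $Q$.

Apply Proposition~\ref{prop_generic} on $L'$. We obtain $h_p=S(\xi_p;y_p)$ and polynomial maps $\xi'_p$ close to $\xi_p$. Let $Z_p$ be the critical set of $F_p:=S(\xi'_p;y_p)$. It is algebraic of dimension at most $n-2$, and $\{(p,z):z\in Z_p\}$ is closed. If the approximations are good enough, then by Cauchy's estimates:
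\begin{itemize}
\item $Z_p\cap K=\emptyset$ for all $p$;
\item for $p\in N$ and $u\in[0,1]$, the map $S((1-u)\xi'_p+u\xi_p;y_p)$ is a submersion along $L$.
\end{itemize}
In particular $Z_p\cap L=\emptyset$ for $p\in N$. Let $\varphi_p$ be the family given by Theorem~\ref{thm_avoid}. Let $\chi:P\to[0,1]$ be continuous, equal to $1$ near $Q$ and supported in $\Int N$. Put
\[ G_p:=\begin{cases} S\big((1-\chi(p))\xi'_p+\chi(p)\xi_p;\,y_p\big)&\text{if }p\in N,\\ F_p\circ\varphi_p&\text{if }p\notin N.\end{cases} \]
This family is continuous, because $\varphi_p=\id$ on $N$. Each $G_p$ is a submersion along $L$, and hence near $L$ by compactness. It is close to $f_p$ on $K$ if $\varphi_p$ is close enough to the identity there.
\end{proof}

\subsection{Noncritical extensions}

\begin{lemma}\label{lem_bump}
Let $B$ be a convex bump on $A$. Let $f_p$ be a family of holomorphic submersions to $Y$, defined near $A$ for all $p$ and near $A\cup B$ for $p$ near $Q$. Then there is a family $f'_p$ of holomorphic submersions near $A\cup B$ that is arbitrarily $C^1$-close to $f_p$ on $A$ and equals $f_p$ for $p$ near $Q$.
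\end{lemma}

\begin{proof}
Work in the coordinates near $B$. Choose compact convex neighborhoods $K$ of $A\cap B$ and $L\supset K$ of $B$, so small that Proposition~\ref{prop_convex} applies. Let $G_p$ be the resulting submersions. Fix an open set $W$ with $A\cap B\subset W\Subset\Int K$.

By Lemma~\ref{lem_complement}, choose a family of holomorphic complements $T_p(z)\subset\C^n$ to $\ker df_p(z)$ near $K$. Suppose that $G_p$ is close enough to $f_p$ on $K$. By the implicit function theorem, for $z$ near $\ov W$ there is a unique small $w_p(z)\in T_p(z)$ with
\[ G_p(z+w_p(z))=f_p(z). \]
The maps $\gamma_p:=\id+w_p$ form a family of injective holomorphic maps on $W$. They tend to the identity as $G_p$ tends to $f_p$ on $K$, and $\gamma_p=\id$ for $p$ near $Q$.

Theorem~\ref{thm_split} gives families $\alpha_p$ and $\beta_p$ with $\gamma_p\circ\alpha_p=\beta_p$ near $A\cap B$. They are close to the identity on neighborhoods of $A$ and $B$ that do not depend on the quality of the approximation. So we may assume that $\beta_p$ maps a neighborhood of $B$ into $L$, and that $\alpha_p$ maps a neighborhood of $A$ into the domain of $f_p$. Near $A\cap B$,
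\[ f_p\circ\alpha_p=G_p\circ\gamma_p\circ\alpha_p=G_p\circ\beta_p. \]
Hence $f_p\circ\alpha_p$ and $G_p\circ\beta_p$ patch together to the required family. For $p$ near $Q$ we have $\alpha_p=\beta_p=\id$ and $G_p=f_p$.
\end{proof}

\begin{lemma}\label{lem_noncrit}
In the situation of Theorem~\ref{thm_bumps}, the pair $A=\{\tau\le a\}\subset A'=\{\tau\le b\}$ is extendable.
\end{lemma}

\begin{proof}
Let $\theta$ be solved over $A$. Finitely many applications of Lemma~\ref{lem_bump} give submersions $f'_p$ near $A'$ such that $df'_p$ is close to $\theta_p$ over $A$. Moreover $df'_p=\theta_p$ for $p$ in a polyhedral neighborhood $N$ of $Q$. Join $\theta$ to $df'$ by the short homotopy over $P\times A$ and by the constant homotopy over $N\times A'$. Since $A'$ is $A$ with a collar attached, $(P\times A)\cup(N\times A')$ is a deformation retract of $P\times A'$. So this homotopy extends over $P\times A'$ with the same ends.
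\end{proof}

\subsection{Crossing a critical level}

\begin{lemma}\label{lem_handle}
In the situation of Theorem~\ref{thm_handle}, the pair $A\subset A\cup E$ is extendable.
\end{lemma}

\begin{proof}
Let $\theta$ be solved over $A$, and let $g_p:X\to Y$ be the map underlying $\theta_p$. We first pass to vector-valued maps. The sublevel set $A$ is holomorphically convex. By Theorem~\ref{thm_oka}, $g_p$ is homotopic to a family of holomorphic maps $h_p:X\to Y$, by a homotopy that is holomorphic near $A$ and stationary for $p$ near $Q$. Put
\[ \sigma_p(x,t):=S(t;h_p(x)). \]
By Lemma~\ref{lem_lift}, near $A\cup E$ we have $g_p(x)=\sigma_p(x,\xi_p(x))$. Here $\xi_p$ is a continuous map to some $\C^M$ that is holomorphic near $A$ and vanishes for $p$ near $Q$. Moreover $\partial_t\sigma_p$ is surjective along the graph of $\xi_p$.

Call a pair $(t,\omega)\in\C^M\times\Hom(T_xX,\C^M)$ \emph{regular} at $(p,x)$ if
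\begin{equation}\label{eq_regular}
\partial_x\sigma_p(x,t)+\partial_t\sigma_p(x,t)\circ\omega
\end{equation}
is surjective. For $t=\xi_p(x)$, the maps $\omega$ for which \eqref{eq_regular} equals $\theta_p(x)$ form a nonempty affine space, varying continuously with $(p,x)$. Using a partition of unity, we choose such an $\omega_p(x)$ continuously near $A\cup E$. We can take $\omega_p=d\xi_p$ near $A$ and $\omega_p=0$ for $p$ near $Q$.

In the chart containing $E\subset\R^k$, write $\omega=(\omega_1,\dots,\omega_n)$ with $\omega_j\in\C^M$. Regard $(\xi,\omega_{k+1},\dots,\omega_n)$ as the unknown map on $E$, and $(\omega_1,\dots,\omega_k)$ as the formal derivative of $\xi$. Then regularity is an open first order relation.

This relation is ample. After a linear change of coordinates on $\R^k$, moving in a principal subspace changes only $\omega_1$ and the formal derivatives of $\omega_{k+1},\dots,\omega_n$. The latter are unconstrained. The first column of \eqref{eq_regular} is a complex affine function of $\omega_1$, and the other columns are fixed. So the set of allowed $\omega_1$ is empty, or all of $\C^M$, or the complement of a complex affine hyperplane. In the last case it is connected and its convex hull is $\C^M$.

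By Theorem~\ref{thm_ci}, we can deform $(\xi_p,\omega_p)$ over $E$, through regular pairs, to smooth pairs $(\tilde\xi_p,\tilde\omega_p)$ with $\tilde\omega_p|_{TE}=d\tilde\xi_p$. The deformation is stationary near $\partial E$ and for $p$ near $Q$, and we extend it over $A$ as the constant deformation.

For each $p$, Theorem~\ref{thm_handle}(c) gives a holomorphic map near $A\cup E$ whose $1$-jet is close to $(\tilde\xi_p,\tilde\omega_p)$ on $A\cup E$. The same map works for nearby parameters, and for $p$ near $Q$ we may use the zero map. A partition of unity on $P$ yields a family $\xi'_p$ of such approximations that vanishes for $p$ near $Q$. Regularity is an open condition, so
\[ f'_p(x):=\sigma_p(x,\xi'_p(x)) \]
is a submersion near $A\cup E$. It equals $h_p=g_p$ for $p$ near $Q$. Inserting the deformation of regular pairs into \eqref{eq_regular}, and following it by a short homotopy, we obtain the required homotopy from $\theta$ to $df'$ over $A\cup E$.
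\end{proof}

\subsection{Proof of Theorem~\ref{thm_main}}
Let $\rho$ be given by Theorem~\ref{thm_handle}, with $U$ so small that $\theta$ is solved over $\{\rho\le0\}$.

Consider a critical value $c$, with data $a_0,a,b,E,\tau$. We claim that $\{\rho\le a_0\}\subset\{\rho\le b\}$ is extendable. By Lemmas~\ref{lem_noncrit} and~\ref{lem_handle}, a family that is solved over $\{\rho\le a_0\}$ can be deformed to one that is solved over $\{\rho\le a\}\cup E$. This set contains $\{\tau\le0\}$, so the new family is solved over $\{\tau\le\delta\}$ for some $\delta>0$. Lemma~\ref{lem_noncrit}, applied to $\tau$, deforms it to a family that is solved over $\{\tau\le1\}\supset\{\rho\le b\}$. All these homotopies can be taken small over $\{\rho\le a_0\}$, which proves the claim.

Together with Lemma~\ref{lem_noncrit} for $\rho$, this gives regular values $0=c_0<c_1<\dots\to\infty$ such that each pair $A_j\subset A_{j+1}$ is extendable, where $A_j:=\{\rho\le c_j\}$. Fix $\eps>0$ and put $\theta^0:=\theta$. Choose successively homotopies from $\theta^j$ to a family $\theta^{j+1}$ that is solved over $A_{j+1}$. We take them stationary on $Q$ and $2^{-j-1}\eps$-close to $\theta^j$ over $A_j$.

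Run the $j$-th homotopy during the time interval $[1-2^{-j},1-2^{-j-1}]$. The metric on $\cF$ is complete, so the concatenation extends continuously to time $1$ as a homotopy of sections of $\cF$. It is stationary on $Q$ and stays $\eps$-close to $\theta$ over $K$. On each compact set its end is a uniform limit of differentials of holomorphic maps. So it is the differential of a holomorphic map, and this map is a submersion because its differential lies in $\cF$. \qed

\section{Proofs of the main theorems}\label{sec_proofs}

\begin{proof}[Proof of Theorem~\ref{thm_general}]
Consider a map $(D^k,S^{k-1})\to(\FSub(X,Y),\Sub(X,Y))$, $k\ge0$. After a radial reparametrization it takes values in $\Sub(X,Y)$ near $S^{k-1}$. Apply Theorem~\ref{thm_main} with $(P,Q)=(D^k,S^{k-1})$ and $K=\emptyset$. It shows that the map is homotopic, relative to $S^{k-1}$, to a map into $\Sub(X,Y)$. Hence the inclusion is a weak homotopy equivalence.
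\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_euclid}]
The space $\FSub(X,\C^q)$ is the product of $\Cofr_q(X)$ with the contractible space of continuous maps $X\to\C^q$. Now apply Theorem~\ref{thm_general}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor_conn}]
The space $\Cofr_q(X)$ consists of the sections of a bundle whose fiber is homotopy equivalent to the Stiefel manifold of $q$-frames in $\C^n$. This fiber is $2(n-q)$-connected. A Stein manifold of dimension $n$ has the homotopy type of a CW complex of dimension at most $n$. So the space of sections is $(2(n-q)-n)$-connected. For $q=1$ the fiber is homotopy equivalent to an oriented sphere $S^{2n-1}$. Obstruction theory then identifies $\pi_{n-1}$ of the space of sections with $H^n(X;\pi_{2n-1}S^{2n-1})=H^n(X;\mathbb Z)$. The last assertion is the case $n=2$, $q=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_runge}]
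The set $K$ is polynomially convex, and $\C^n$ deformation retracts onto a small convex neighborhood of it. So the family $df_p$ extends from a neighborhood of $K$ to a family in $\FSub(\C^n,Y)$. Apply Theorem~\ref{thm_main} with $X=\C^n$ and $Q=\emptyset$.
\end{proof}

\end{document}
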